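\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\p}{\mathbb P}
\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\f}{\mathbb F}
\renewcommand{\a}{\mathbb A}
\newcommand{\gm}{\mathbb G_m}
\newcommand{\map}{\dashrightarrow}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\lt}{(\!(\mathbf t)\!)}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Br}{\operatorname{Br}}
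\newcommand{\Brn}{\operatorname{Br}_{\rm nr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ram}{\operatorname{ram}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spc}{\operatorname{sp}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\pa}{\operatorname{par}}
\newcommand{\iw}{i_W}

\begin{document}

\title{Symmetric powers of orthogonal Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $Q^n\subset\p^{n+1}$ be a smooth quadric over a field $k$ and
$X=\OG(\p^m,Q^n)$ the variety of $m$-planes contained in it. For the generic
quadric, with $m$ and $n-2m$ large, we determine which symmetric powers of $X$
are stably birational to each other. If $n>2m$ then $X$ and all its symmetric
powers become rational as soon as $X$ acquires a point, so the problem is an
arithmetic one.

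It comes from Koll\'ar's study of polynomial solutions of quadratic equations
\cite{k-quad}, where $\sym^2\OG(\p^2,Q^n)$ governs the space of quadratic maps
$\p^2\map Q^n$. The symmetric powers of a quadric \cite{k-quad}, or of a
Severi--Brauer variety \cite{k-sb}, fall into finitely many stable birational
classes. Koll\'ar asked, with some doubt about the outcome, whether this pattern
extends to $X$.

\begin{ques}[{\cite[Sec.9]{k-quad}}]\label{main.ques}
Let $X=\OG(\p^m,Q^n)$.
\begin{enumerate}
\item Is $\sym^dX$ rational when $2^{m+1}$ divides $d$?
\item Is $\sym^dX$ rational whenever it has a $k$-point?
\item Is the stable birational class of $\sym^dX$ determined by the largest
power of 2 dividing $d$?
\end{enumerate}
\end{ques}

He proved that $\sym^dX$ is stably birational to $X$ for every odd $d$. We show
that in general there are no other coincidences.

Fix a field $k_0$ of characteristic 0. By the {\it generic quadric} we mean
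$\sum a_ix_i^2=0$ over the field $k=k_0(a_0,\dots,a_{n+1})$. A {\it generic
product of conics} is defined similarly, all coefficients being independent
variables.

\begin{thm}\label{main.thm}
Let $Q^n$ be the generic quadric and $X=\OG(\p^m,Q^n)$, where $m\geq 80$ and
$n\geq 2m+5000$. For $d,e\geq 0$, the varieties $\sym^dX$ and $\sym^eX$ are
stably birational iff $d=e$ or both $d$ and $e$ are odd.
\end{thm}

Taking $e=0$ we see that no $\sym^dX$ with $d\geq 1$ is stably rational, although
it is unirational over $k$ if $2^{m+1}\mid d$. Thus all three parts of Question
\ref{main.ques} have a negative answer, and (3) fails for every pair of distinct
even degrees to which it applies.

Some of the symmetric powers can already be told apart by the fields over which
they have points. Recall that the {\it index} of a variety is the greatest common
divisor of the degrees of its closed points.

\begin{thm}\label{deg.thm}
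Let $X$ be the generic product of 10 conics, or $X=\OG(\p^m,Q^n)$ where $Q^n$ is
the generic quadric, $m\geq 199$ and $n\geq 2m$. For every odd $N\geq 1$ there is
a field $K\supset k$ such that $X_K$ has index 16 and, among the degrees of its
closed points, the smallest one not divisible by 32 is $16N$.
\end{thm}

Hence, for $n>2m$, the $\sym^{16N}X$ with $N$ odd are pairwise not stably
birational. This covers the maximal orthogonal Grassmannians, which are outside
the range of Theorem \ref{main.thm}. The next two corollaries are proved together
with Theorem \ref{deg.thm} in Section \ref{sec.deg}.

\begin{cor}\label{zeta.cor}
For $X$ as in Theorem \ref{deg.thm}, with $n>2m$ in the second case, the motivic
zeta function $Z_X(t)=\sum_d[\sym^dX]t^d$ is not rational. That is, there is no
polynomial $B(t)$ over $K_0({\rm Var}_k)$ with $B(0)=1$ such that $B(t)Z_X(t)$
is a polynomial. The same holds modulo the class of $\a^1$.
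\end{cor}

\begin{cor}\label{totaro.cor}
Let $G$ be the split group $\SO_l$ or $\Spin_l$ with $l\geq 400$. For every odd
$N$ there is a $G$-torsor of index 16, over some field, whose smallest splitting
degree not divisible by 32 is $16N$.
\end{cor}

Totaro \cite[Question 0.2]{totaro} asked whether a torsor of index $d$ has a point
of degree dividing $d$. Gordon-Sarney and Suresh \cite{gs-s} found counterexamples
for tori and for non-simple semisimple groups, and asked about absolutely simple
groups. By Corollary \ref{totaro.cor}, even for a fixed split simple group the
index cannot be computed from points of bounded degree. By contrast, the answer
is positive over iterated Laurent series fields with algebraically closed residue
field of characteristic 0 \cite{ors}.

Following Voisin \cite{voisin}, $\CH_0(X)$ is called {\it bounded} if there is a
$d_0$ such that, over every field extension, every zero-cycle of degree
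$\geq d_0$ is rationally equivalent to an effective one. The varieties of Theorem
\ref{deg.thm} clearly have unbounded $\CH_0$. There is also a small explicit
example, on which all our constructions are based.

\begin{thm}\label{five.thm}
Let $Y$ be the product of the 5 conics over $k_0(t_1,\dots,t_4)$ that correspond
to the quaternion algebras
$$
(t_1,t_3),\quad (t_1,t_4),\quad (t_2,t_3),\quad (t_2,t_4),\quad (t_1t_3,t_2t_4).
$$
Then $\CH_0(Y)$ is unbounded, and the $\sym^{16N}Y$ for $N\geq 0$ are pairwise
not stably birational.
\end{thm}

For geometrically rational surfaces the picture is the opposite. There are
boundedness results for zero-cycles \cite{ct,voisin} and rationality results for
zeta functions \cite{porzio}. Unboundedness goes back to Mumford \cite{mumford}
and irrational zeta functions to Larsen and Lunts \cite{l-l}; both use
differential forms. The closest earlier results are the following two.

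$\bullet$ Voisin \cite{voisin} proves that many Fano hypersurfaces have unbounded
$\CH_0$, and that the smallest odd degree of a point on the generic quartic
3-fold is unbounded over field extensions. She uses differential forms on a
specialization to characteristic 2.

$\bullet$ Ershov \cite{ershov} gives complex rationally connected varieties whose
symmetric powers are pairwise not stably birational, and whose zeta functions are
irrational. One of his invariants is the index of an unramified Brauer class.

These examples are not stably rational over $\bar k$, and the invariants used
vanish for geometrically rational varieties. For projective homogeneous
varieties, Chernousov and Merkurjev \cite{c-m} showed that $\CH_0$ can have
torsion. In view of \cite{krashen}, the irrationality of some symmetric powers of
such varieties is implicit in their work. What is new here is that the symmetric
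powers never stabilize.

Our approach is the following. Over an iterated Laurent series field, the
ramified points of $X$ are parametrized by varieties over the residue field, and
these need not be geometrically rational. We choose the quadric so that a variety
of the type used by Saltman against Noether's problem \cite{saltman} occurs in
this way. Its Brauer class yields an invariant of zero-cycles on $X$ (Section
\ref{sec.inv}). As in \cite{ershov}, the index of a sum of Brauer classes then
plays the role of the rank of Mumford's 2-form (Section \ref{sec.sym}). In
Section \ref{sec.deg} we also use Voisin's idea of adjoining a generic point of
degree $N$ and testing on the diagonal.

\begin{rem}
The numerical bounds have not been optimized. The method needs $m$ to be large,
and it leaves (\ref{main.ques}.3) open for small $m$, in particular for lines and
planes.
\end{rem}

\begin{notation}\label{not}
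Let $\kappa$ be an algebraic closure of $k_0$. From now on all fields, other than
$k_0$, $k$ and $k_0(t_1,\dots,t_4)$, contain $\kappa$. In particular $-1$ is a
square. We write $F^*/2$ for the group of square classes and $\iw(q)$ for the
Witt index. The symbol $(x,y)\in\Br(F)$ is alternating on $F^*/2$. It vanishes
iff $\langle 1,x,y\rangle$ is isotropic. The norm form $\langle 1,x,y,xy\rangle$
is hyperbolic if $(x,y)=0$ and anisotropic otherwise.

$\Brn(F)$ is the group of classes that are unramified at all discrete valuations
of $F$ trivial on $\kappa$. For a $\kappa$-variety $P$ set
$\Brn(P):=\Brn(\kappa(P))$. This is a stable birational invariant, equal to the
Brauer group of any smooth projective model. Unramified classes stay unramified
under corestriction, and under restriction to a subvariety of a smooth variety.
We use the following standard facts; \cite{ct-s} is a general reference.
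\begin{enumerate}
\item We have $\ind(\cores_{F'/F}\alpha)\leq\ind(\alpha)^{[F':F]}$. The index does not
increase under restriction to a subvariety of a smooth variety, and it is
unchanged by purely transcendental extensions.
\item If $C$ is the conic of a symbol $\delta\in\Br(F)$ then
$\ind(\alpha_{F(C)})$ is the minimum of $\ind\alpha$ and $\ind(\alpha+\delta)$
\cite{s-vdb}.
\item For a torus $T$ over $\kappa$ with character lattice $\hat T$, symbols give
$\Br(T)\cong\wedge^2\hat T\otimes\q/\z$ \cite{magid}. An element of rank $2l$ in
$\Br(T)[2]=\wedge^2(\hat T/2)$ has index $2^l$ over $\kappa(T)$.
\item If $B$ is a smooth projective curve over $F$, $\alpha\in\Br(B)$ and
$h\in F(B)^*$, then $\sum_b\ord_b(h)\cores_{F(b)/F}\alpha(b)=0$.
\item If $n>2m$ and $\OG(\p^m,Q^n)$ has a point then it is rational
\cite[Sec.8]{k-quad}. Weil restrictions and symmetric powers of rational
varieties are rational \cite{mattuck}.
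\end{enumerate}
\end{notation}

\section{Saltman's Brauer class}\label{sec.salt}

Apart from the form of the statements, the material in this section is known; see
\cite{saltman,bogomolov}. We give the proofs since they are short.

\begin{defn}\label{adm.defn}
Let $V=\f_2^4$, with basis $e_1,\dots,e_4$. Let $\omega$ be the symplectic form
with $\omega(e_1,e_2)=\omega(e_3,e_4)=1$ for which $e_1,e_2$ are orthogonal to
$e_3,e_4$. The kernel of $\omega:\wedge^2V\to\f_2$ is spanned by
$$
e_1\wedge e_3,\quad e_1\wedge e_4,\quad e_2\wedge e_3,\quad e_2\wedge e_4,\quad
(e_1+e_3)\wedge(e_2+e_4).
\eqno{(\ref{adm.defn}.1)}
$$
A homomorphism $c:V\to F^*/2$ is {\it admissible} if the 5 symbols corresponding
to (\ref{adm.defn}.1) vanish. Then, with $\beta(c):=\bigl(c(e_1),c(e_2)\bigr)$,
$$
\bigl(c(\chi),c(\chi')\bigr)=\omega(\chi,\chi')\,\beta(c)
\qtq{for all $\chi,\chi'\in V$.}
\eqno{(\ref{adm.defn}.2)}
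$$
If $c$ is trivial on a hyperplane then it is admissible and $\beta(c)=0$.

Let $W\to\gm^4$ be the fiber product of the 5 conic bundles given by
(\ref{adm.defn}.1). It is a smooth variety, and the admissible homomorphisms are
those that come from $F$-points of $W$. Let $\beta\in\Br(W)$ be the tautological
class.
\end{defn}

Below, a {\it Laurent field} is a finite extension of an iterated Laurent series
field, with its natural henselian valuation. If $\Lambda$ is the value group, an
element is called {\it even} if its value lies in $2\Lambda$, and {\it odd}
otherwise. Springer's theorem \cite[Sec.VI.1]{lam} says the following. If we group
the entries of a diagonal form according to their values in $\Lambda/2\Lambda$,
then its Witt index is the sum of the Witt indices of the groups, and these can be
computed in the residue field.

\begin{lem}\label{dich.lem}
Let $L$ be a Laurent field.
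\begin{enumerate}
\item If $x$ is odd and $(x,y)=0$ then $y\in\{1,x\}$ in $L^*/2$.
\item If $c:V\to L^*/2$ is admissible, then either every $c(\chi)$ is even, or
$\ker c$ is a hyperplane and $\beta(c)=0$.
\item If $c$ is admissible over any field $F$ then $\beta(c)\in\Brn(F)$.
\end{enumerate}
\end{lem}

Proof. For (1) apply Springer's theorem to $\langle 1,x,y\rangle$.

For (2) assume that $c(\chi)$ is odd. By (1), $c(\chi^\perp)=\{1,c(\chi)\}$. So
$c$ is trivial on a complement of $\chi$ in $\chi^\perp$. Such a complement is a
non-degenerate plane, hence $\beta(c)=0$. Now all the symbols
(\ref{adm.defn}.2) vanish, and (1) gives $c(V)=\{1,c(\chi)\}$.

By (2), over every completion $\beta(c)$ is either 0 or a symbol of two units.
This proves (3). \qed

\begin{defn}\label{mon.defn}
Let $T$ be a torus over $\kappa$. Take a diagonal form $q$ whose entries are
characters of $T$, and an integer $w$ with $2w<\dim q$. The totally isotropic
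$w$-dimensional subspaces form a smooth projective family over $T$ with
geometrically integral fibers. A {\it monomial family} $P\to T$ is a fiber product
of such families. For example, $W\to\gm^4$ is one.

The fibers over $c$ and over $c\lambda^2$ are isomorphic, naturally in
$\lambda\in T$. Hence $P$ is unirational.
\end{defn}

\begin{lem}\label{mon.lem}
If $P\to T$ is a monomial family then $\Brn(P)$ is contained in the image of
$\Br(T)[2]$.
\end{lem}

Proof. The geometric generic fiber is a flag variety. Its Brauer group is trivial
and its Picard group is a permutation module for the Galois group. So every
$\gamma\in\Brn(P)$ is the pull-back of some $\gamma_0\in\Br(\kappa(T))$. Since all
fibers are smooth and geometrically integral, $\gamma_0$ has no residues on $T$.
Thus $\gamma_0=\sum_{i<j}a_{ij}\,x_i\wedge x_j$, where the $x_i$ are coordinates
on $T$ and $a_{ij}\in\q/\z$.

After the substitution $x_i=y^2$, the family is constant in $y$, so it extends
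smoothly over $y=0$. Hence the pull-back of $\gamma_0$ has no residue along $y=0$.
This says that $2a_{ij}=0$ for every $j$. \qed
\medskip

The second part of the next lemma is a special case of the results of
\cite{llz}.

\begin{lem}\label{symbr.lem}
Let $P_1,\dots,P_l$ be unirational $\kappa$-varieties of dimension $\geq 2$.
\begin{enumerate}
\item $\Brn(\prod P_i)=\bigoplus\Brn(P_i)$.
\item Let $F_0$ be the function field of $\prod\sym^{f_i}P_i$, and let
$F_{0i}\supset\kappa(P_i)$ be the extension of $F_0$ of degree $f_i$ obtained by
marking a point in the $i$th factor. Then every $\gamma\in\Brn(F_0)$ is of the
form $\sum_i\cores_{F_{0i}/F_0}\gamma_i$, where $\gamma_i\in\Brn(P_i)$.
\end{enumerate}
\end{lem}

Proof. We may assume that the $P_i$ are smooth and projective. Then $\pic(P_i)$ is
a lattice, $\Br(P_i)$ is finite, and neither changes under extensions of the
algebraically closed ground field. For $F=\kappa(P_1)$, the Hochschild--Serre
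spectral sequence gives $\Br\bigl((P_2)_F\bigr)=\Br(F)\oplus\Br(P_2)$. Restricting
to $P_1\times\{\mbox{point}\}$, we get (1).

For (2) set $Z=\prod P_i^{f_i}$ and $G=\prod S_{f_i}$. The pull-back of $\gamma$
to $Z$ is $G$-invariant. By (1) it equals the pull-back of some
$\sum\cores\gamma_i$. Subtracting this, we may assume that $\gamma$ vanishes on
$Z$.

The open set $Z^\circ$ on which $G$ acts freely has a complement of codimension
$\geq 2$, and $\pic(Z^\circ)=\pic(Z)$ is a permutation module. By the spectral
sequence for $Z^\circ\to Z^\circ/G$, the class $\gamma$ is the image of some
$\gamma'\in H^2(G,\kappa^*)$. Choose dominant maps $\a^{n_i}\map P_i$. The
pull-back of $\gamma$ to the rational variety $\prod\sym^{f_i}\a^{n_i}$ is
unramified, hence zero. The same spectral sequence for
$\prod(\a^{n_i})^{f_i}$, whose Picard group is trivial, shows that
$\gamma'=0$. \qed

\begin{cor}\label{WN.cor}
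Let $\beta_1,\dots,\beta_N$ be the pull-backs of $\beta$ to $W^N$. They form an
$\f_2$-basis of $\Brn(W^N)$, and $\beta_1+\cdots+\beta_N$ has index $2^N$ over
$\kappa(W^N)$.
\end{cor}

Proof. By (\ref{not}.2), the index is the minimum of the indices of the classes
$\sum_j\alpha_j$ on $(\gm^4)^N$. Here $\alpha_j\in\wedge^2V$ is a class on the
$j$th factor with $\omega(\alpha_j)=1$. Such a sum has rank at least $2N$, and
equality is attained. Now use (\ref{not}.3). In particular $\beta\neq0$, and the
first claim follows from Lemmas \ref{dich.lem}, \ref{mon.lem} and
\ref{symbr.lem}. \qed

\section{Quadrics over Laurent series fields}\label{sec.laur}

\begin{say}[Finite extensions]\label{ext.say}
Set $F\lt:=F(\!(t_1)\!)\cdots(\!(t_r)\!)$ and $M:=\f_2^r$. For $\chi\in M$ let
$t^\chi$ be the corresponding square-free monomial. We identify $V$ with the span
of the first 4 basis vectors of $M$.

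Let $L/F\lt$ be finite, with ramification index $\ram(L)$. Its residue field
$F_L$ is identified with the algebraic closure of $F$ in $L$. Then
$[L:F\lt]=\ram(L)\cdot[F_L:F]$ and $\Br(F_L)\to\Br(L)$ is injective. Set
$$
U(L):=\{\chi\in M: t^\chi \mbox{ is even in } L\}\qtq{and}\rho(L):=\dim U(L).
$$
Note that $2^{\rho(L)}$ divides $\ram(L)$. For $\chi\in U(L)$, the square class of
$t^\chi$ lies in $F_L^*/2$.

Apply the theory of elementary divisors to the value groups, and then Hensel's
lemma. We get a basis $t'_1,\dots,t'_r$ of the group of monomials, integers
$n_j\geq1$ and elements $c_j\in F_L^*$ such that
$$
L=F_L\lt\Bigl(\sqrt[n_1]{c_1t'_1},\dots,\sqrt[n_r]{c_rt'_r}\Bigr).
\eqno{(\ref{ext.say}.1)}
$$
Here $U(L)$ is spanned by those $t'_j$ for which $n_j$ is even, and these satisfy
$t'_j=c_j$ in $L^*/2$.

For a subspace $U\subset M$ and a homomorphism $c:U\to F^*/2$, set
$$
F\{U,c\}:=F\lt\Bigl(\sqrt{c(\chi)t^\chi}:\chi\in U\Bigr).
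$$
This field $L$ is totally ramified of degree $|U|$. It has $U(L)=U$, and
$t^\chi=c(\chi)$ in $L^*/2$ for $\chi\in U$.
\end{say}

\begin{say}[Specializing the generic quadric]\label{gen.say}
Every smooth quadric $\sum a'_ix_i^2=0$ over $F\lt$ is a base change of the
generic one. Indeed, choose $y_i\in F\lt$ that are algebraically independent over
$\kappa(a'_0,\dots,a'_{n+1})$, and embed $k$ by $a_i\mapsto a'_iy_i^2$. The same
applies to products of conics. So it is enough to prove our theorems for suitable
quadrics and conics over Laurent series fields.
\end{say}

The next lemma lets us impose several conditions at once by a single inequality
for a Witt index.

\begin{lem}\label{block.lem}
Let $b_1,\dots,b_l$ be the last $l$ variables of $F\lt$. Let
$\varphi_1,\dots,\varphi_l$ be diagonal forms of dimension $\leq D$, each of whose
entries is an element of $F^*$ times a monomial in the other variables. Let $q$ be
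the sum of $b_1\varphi_1,\dots,b_l\varphi_l$ and of $h$ hyperbolic planes. Then,
for every finite extension $L/F\lt$,
$$
0\leq \iw(q_L)-h-\sum_i\iw(\varphi_{i,L})\leq D\rho(L).
$$
\end{lem}

Proof. The first inequality is clear. For the second we may assume that $h=0$.
Let $M'\subset M$ be spanned by the other variables. Group the $b_i$ according to
their classes in $M/(M'+U(L))$. These classes span a space of dimension
$\geq l-\rho(L)$, so there are at least $l-\rho(L)$ groups. Thus at most
$2\rho(L)$ of the $b_i$ belong to groups with more than one member.

By Springer's theorem, $\iw(q_L)$ is the sum of the Witt indices of the groups. A
group with a single member $b_i$ contributes $\iw(\varphi_{i,L})$. Any other
group contributes at most $D/2$ per member. \qed

\begin{say}[The test quadric]\label{test.say}
Let $m,n$ be as in Theorem \ref{main.thm}. We use the variables
$t_1,\dots,t_4$, then 30 variables $s_1,\dots,s_{30}$, and then the $b_i$. Let
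$\sigma_i\in M$ be the basis vector of $s_i$. In Lemma \ref{block.lem} take
$h=m-79$ and the following forms $\varphi$.

-- 16 copies of $\langle 1,t^\chi,t^{\chi'}\rangle$ for each of the 5 bivectors
$\chi\wedge\chi'$ in (\ref{adm.defn}.1).

-- 80 copies of $\langle 1,s_i\rangle$ for each $i=1,\dots,30$.

-- $n-2m-4880$ copies of $\langle 1\rangle$.

\noindent
This gives a form $q$ of dimension $n+2$ over $\kappa\lt$, all of whose entries
can be taken to be monomials. Let $X$ be the Grassmannian of $m$-planes in
$(q=0)$. It has an $L$-point iff $\iw(q_L)\geq h+80$. Consider the conditions
\begin{enumerate}
\item[(a)] some $s_i$ is a square in $L$,
\item[(b)] $\chi\mapsto t^\chi$ is an admissible homomorphism $V\to L^*/2$.
\end{enumerate}
Each of them implies that $X(L)\neq\emptyset$. If both fail and $\rho(L)\leq 5$,
then Lemma \ref{block.lem} gives $\iw(q_L)\leq h+64+15$. So, for every $F$ and
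every finite $L/F\lt$,
$$
\mbox{if $\rho(L)\leq5$, then $X(L)\neq\emptyset$ iff (a) or (b) holds.}
\eqno{(\ref{test.say}.1)}
$$
The variety $Y$ of Theorem \ref{five.thm} also satisfies (\ref{test.say}.1). In
that case $r=4$ and there are no variables $s_i$.
\end{say}

\section{Degrees of closed points}\label{sec.deg}

Set $\chi_i=e_i$ for $i\leq4$ and $\chi_5=e_1+\cdots+e_4$. Then $\sum\chi_i=0$,
and every hyperplane of $V$ misses at least two of the $\chi_i$. Given
$u_1,\dots,u_5,v_1,\dots,v_5\in F^*$, a {\it solution} over $F'\supset F$ is an
admissible $c:V\to {F'}^*/2$ such that
$$
\bigl(u_ic(\chi_i),\,v_i\bigr)=0\qtq{for $i=1,\dots,5$.}
$$
For $v_i=1$ these extra conditions are empty, while near $v_i=0$ they determine
$c$. The proof of the next result compares these two limits.

\begin{prop}\label{sol.prop}
For every odd $N$ there are a field $F$ and $u_i,v_i\in F^*$ such that the $v_i$
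are independent in $F^*/2$, and $N$ is the smallest odd degree of an extension of
$F$ over which there is a solution.
\end{prop}

Proof. Let $c_j(\chi_i)$ be the monomial functions on the $j$th factor of $W^N$.
Let $Z$ be the variety over $W^N\times\gm^5\times\a^5$, with coordinates $u_i$ on
$\gm^5$ and $v_i$ on $\a^5$, defined by
$$
y_{ij}^2-v_iz_{ij}^2=u_ic_j(\chi_i)\qtq{for $1\leq i\leq5$, $1\leq j\leq N$.}
$$
It is smooth over the base, with geometrically integral generic fiber. So $Z$ is
smooth and integral. The group $S_N$ acts by permuting the index $j$. Set
$F:=\kappa(Z)^{S_N}$. Then $c_1$ is a solution over an extension of degree $N$.

Let $c'$ be a solution over an extension $F'/F$ of odd degree $N'$. Set
$$
\gamma:=\cores_{F'/F}\beta(c')\in\Brn(F).
$$
Its index is at most $2^{N'}$. We view it as an $S_N$-invariant class on $Z$.

Let $\Delta\subset Z$ be the diagonal, where the data are the same for all $j$.
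Let $Z_1$ be the locus where all $v_i=1$. Let $\Delta_0$ and $\Delta_1$ be the
loci in $\Delta$ where all $v_i=0$, resp.\ all $v_i=1$. Solving for the $u_i$ we
see that each of $\Delta,\Delta_0,\Delta_1$ is birational to the product of $W$
with an affine space. Factoring $y_{ij}^2-z_{ij}^2$ we see that $Z_1$ is
birational to the product of $W^N$ with an affine space. By Corollary
\ref{WN.cor} and $S_N$-invariance,
$$
\gamma|_\Delta=\epsilon\beta\qtq{and}
\gamma|_{Z_1}=\epsilon_1(\beta_1+\cdots+\beta_N)
\qtq{for some $\epsilon,\epsilon_1\in\f_2$.}
$$
Restricting both to $\Delta_1$ gives $\epsilon=N\epsilon_1=\epsilon_1$. We show
below that $\epsilon=1$. Then $\gamma|_{Z_1}$ has index $2^N$, so $N'\geq N$ by
(\ref{not}.1).

Complete $Z$ at the generic point of $\Delta_0$. The $v_i$ are part of a regular
system of parameters there. So $\kappa(Z)$ embeds into an iterated Laurent series
field $\Omega$ over $\kappa(\Delta_0)$ that has $v_1,\dots,v_5$ among its
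variables. In particular the $v_i$ are independent in $F^*/2$. If $c$ is the
tautological admissible homomorphism over $\kappa(\Delta_0)$ then
$$
\gamma_\Omega=\epsilon\beta(c),\quad \beta(c)\neq0\qtq{and}
u_i=c(\chi_i)\mbox{ in }\Omega^*/2.
$$
The class $\gamma_\Omega$ is the sum of the $\cores_{\Omega'/\Omega}\beta(c')$,
where $\Omega'$ runs through the factors of $F'\otimes_F\Omega$. We claim that
$$
\cores_{\Omega'/\Omega}\beta(c')=[\Omega':\Omega]\,\beta(c).
\eqno{(\ref{sol.prop}.1)}
$$
Summing over all $\Omega'$ then gives $\gamma_\Omega=N'\beta(c)$, so $\epsilon=1$.

Assume first that $\ram(\Omega')$ is even. By (\ref{dich.lem}.2), $\beta(c')$ is
either 0 or a symbol of units. So it comes from the maximal unramified
subextension, and both sides of (\ref{sol.prop}.1) vanish.

If $\ram(\Omega')$ is odd, then every non-empty product of distinct $v_i$ is odd
in $\Omega'$. By (\ref{dich.lem}.1) we have
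$c'(\chi_i)=c(\chi_i)v_i^{\delta_i}$ with $\delta_i\in\{0,1\}$. Since
$\sum\chi_i=0$, the product $\prod v_i^{\delta_i}$ is a square. So all
$\delta_i=0$ and $c'=c$ over $\Omega'$. This proves (\ref{sol.prop}.1). \qed

\begin{say}[Proof of Theorem \ref{deg.thm}]\label{deg.pf}
Take $F,u_i,v_i$ from Proposition \ref{sol.prop}. Over $K=F\lt$ consider the 5
symbols of Theorem \ref{five.thm} and the 5 symbols $(u_it^{\chi_i},v_i)$. These
10 symbols are split by an extension whose degree is a power of 2. They are also
split by the extension $F'\{V,c\}$ of degree $16N$, where $c$ is a solution over a
field $F'$ of degree $N$.

Let $L/K$ split all 10 symbols, and assume that $32\nmid[L:K]$. We apply
(\ref{dich.lem}.2) to $\chi\mapsto t^\chi$ on $V$.

Suppose that some $t^\chi$ is odd. Then the kernel is a hyperplane, so
$8\mid\ram(L)$, and at least two of the $t^{\chi_i}$ are odd. By
(\ref{dich.lem}.1) the corresponding $v_i$ are squares in $F_L$. Thus
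$4\mid[F_L:F]$ and $32\mid[L:K]$, a contradiction.

So $V\subset U(L)$. Then $16\mid\ram(L)$, the degree $[F_L:F]$ is odd, and the
square classes of the $t^\chi$ give a solution over $F_L$. Therefore $[L:K]$ is
divisible by 16 and is at least $16N$. By (\ref{gen.say}), this proves the theorem
for products of conics.

For orthogonal Grassmannians apply Lemma \ref{block.lem} with $h=m-199$. For the
$\varphi$ take 10 copies of the norm form of each of the 10 symbols, and $n-2m$
copies of $\langle1\rangle$. The resulting form $q$ has dimension $n+2$, and
$X(L)\neq\emptyset$ iff $\iw(q_L)\geq h+200$. This holds if all 10 symbols split.
If one of them does not split and $32\nmid[L:K]$, then $\rho(L)\leq4$ and
$\iw(q_L)\leq h+180+16$. So the previous argument applies to $X$ as well. \qed
\end{say}

\begin{say}[Proof of Corollary \ref{totaro.cor}]
Take $n=2m$ in (\ref{deg.pf}). Then $X(L)\neq\emptyset$ iff $q_L$ is hyperbolic.
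The form $q$ has trivial discriminant. Its Clifford invariant is trivial as well,
since each norm form occurs an even number of times. So $q$ and
$q\perp\langle1\rangle$ define torsors under the split groups $\SO_{2m+2}$ and
$\SO_{2m+3}$, and these lift to the spin groups. The spinor norm of a split form
is surjective. Hence each of these torsors is trivial over $L$ iff $q_L$ is
hyperbolic. \qed
\end{say}

\begin{say}[Proof of Corollary \ref{zeta.cor}]
Let $K$ be as in Theorem \ref{deg.thm}. For a smooth projective $K$-scheme, let
$\mu$ be the number of its connected components that have a $K$-point. By
Bittner's presentation \cite{bittner} and the Lang--Nishimura lemma, $\mu$ extends
to a ring homomorphism $K_0({\rm Var}_K)\to\z$, and $\mu(\a^1)=0$. Resolution and
induction on the dimension show that $\mu$ vanishes on every projective scheme
without $K$-points.

Set $\mu_d:=\mu(\sym^dX_K)$. Then $\mu_d=0$ if $16\nmid d$, and also if $d=16N'$
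with $N'<N$ odd. Every effective cycle of degree $16N$ on $X_K$ is a single closed
point. So $\sym^{16N}X_K$ has a $K$-point but its singular locus has none. Thus
$\mu_{16N}$ can be computed on a resolution, and it equals 1.

Let $z(t)=\sum\mu_dt^d$ and let $\zeta$ be a primitive 32nd root of unity. Then
$z(t)-z(\zeta t)$ vanishes at $t=0$ to order exactly $16N$. Suppose that $B$ and
$BZ_X$ are polynomials of degree $\leq D$, with $B(0)=1$. Then $z(t)-z(\zeta t)$
is a rational function whose numerator has degree $\leq 2D$. So $16N\leq 2D$ for
every odd $N$, which is absurd. \qed
\end{say}

\section{Invariants of zero-cycles}\label{sec.inv}

In the last two sections $X$ denotes either the Grassmannian of the test quadric
(\ref{test.say}) or the product of conics $Y$, over $\kappa\lt$. For $Y$, all
statements about the $s_i$ and $\sigma_i$ are empty.

\begin{prop}\label{inv.prop}
For every field $F$ there are homomorphisms
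$$
\br:\CH_0\bigl(X_{F\lt}\bigr)\to\Brn(F)[2]\qtq{and}
\pa_i:\CH_0\bigl(X_{F\lt}\bigr)\to\f_2,
$$
compatible with extensions of $F$, that have the following properties.
\begin{enumerate}
\item Let $x$ be the cycle of degree $|U|$ given by a point of $X$ over
$F\{U,c\}$. Then $\br(x)=\beta(c)$ if $U=V$, and $\br(x)=0$ otherwise. Also,
$\pa_i(x)=1$ iff $U=\langle\sigma_i\rangle$.
\item If $z$ is effective of degree $d$ then $\ind\br(z)\leq2^{d/16}$.
\end{enumerate}
\end{prop}

The plan is to specialize a cycle on $X$ to an invariant cycle on a split
Grassmannian with a group action, and to define the invariants orbit by orbit.

\begin{say}[Orbits]\label{orb.say}
Set $A:=\operatorname{Hom}(M,\pm1)$. Write the test form as
$\langle t^{\psi_0},\dots,t^{\psi_{n+1}}\rangle$. Let $X_0$ be the Grassmannian of
$m$-planes in $\sum x_j^2=0$ over $\kappa$, with $A$ acting on $x_j$ through
$\psi_j$. For $Y$, use the analogous product of 5 conics.

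The group $A$ is the Galois group of
$\tilde K:=F(\!(\tau_1)\!)\cdots(\!(\tau_r)\!)$ over $K:=F\lt$, where
$\tau_j^2=t_j$. The variety $X_K$ is the twist of $X_0$ by this extension. That
is, an $L$-point of $X$ is the same as an equivariant morphism
$\spec(L\otimes_K\tilde K)\to X_0$.

An {\it orbit} over $F$ is a reduced finite $F$-scheme $O$ with an $A$-action such
that $O/A$ is the spectrum of a field $F_O$. Let $U\subset M$ be the annihilator
of the stabilizer of a geometric point. By Kummer theory,
$$
O=\spec F_O\bigl[\sqrt{c(\chi)}:\chi\in U\bigr]
\qtq{for a unique} c:U\to F_O^*/2.
$$
We say that $O$ has {\it type} $(F_O,U,c)$. Its degree is $|U|\cdot[F_O:F]$. There
is an equivariant isomorphism
$$
\spec\bigl(F_O\{U,c\}\otimes_K\tilde K\bigr)\cong O\times_F\spec\tilde K.
\eqno{(\ref{orb.say}.1)}
$$
Hence, if $O$ has an equivariant morphism to $X_0$, then $X$ has a point over
$F_O\{U,c\}$. If moreover $U=V$, then $c$ is admissible by (\ref{test.say}.1).
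For orbits that map to $X_0$ we can therefore define
$$
\br(O):=
\begin{cases}
\cores_{F_O/F}\beta(c)&\mbox{if $U=V$,}\\ 0&\mbox{otherwise,}
\end{cases}
\qquad
\pa_i(O):=
\begin{cases}
[F_O:F]\bmod 2&\mbox{if $U=\langle\sigma_i\rangle$,}\\ 0&\mbox{otherwise.}
\end{cases}
$$
The group $Z_0(X_{0,F})^A$ of invariant zero-cycles is freely generated by the
orbits contained in $X_{0,F}$. So we get homomorphisms $\br$ and $\pa_i$ on this
group. They are compatible with extensions of $F$, and $\br$ takes values in
$\Brn(F)[2]$ by (\ref{dich.lem}.3).
\end{say}

\begin{lem}\label{push.lem}
If $\phi:O\to X_{0,F}$ is equivariant then $\br(\phi_*[O])=\br(O)$ and
$\pa_i(\phi_*[O])=\pa_i(O)$.
\end{lem}

Proof. Let $(F_O,U,c)$ be the type of $O$ and $(F',U',c')$ the type of its image
$O'$. Then $U'\subset U$, $c'$ agrees with $c|_{U'}$ over $F_O$, and
$$
\phi_*[O]=[U:U']\cdot[F_O:F']\cdot[O'].
$$
If $U'=U$ the claim follows from the projection formula. Otherwise the
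multiplicity is even, so we need to show that the invariants of $O$ vanish. Only
$U=\langle\sigma_i\rangle$ and $U=V$ need to be considered. Apply
(\ref{test.say}.1) to $F'\{U',c'\}$. In the first case $U'=0$, which is
impossible. In the second case (b) holds. By (\ref{dich.lem}.2), $c'$ is then
trivial on a hyperplane of $V$. So $\beta(c)=0$. \qed
\medskip

For a field $F'$ let $C(F'):=\bigoplus_\Gamma F'(\Gamma)^*/\{\pm1\}$, where
$\Gamma$ runs through the integral curves in $X_{0,F'}$. Taking divisors gives a
map $\dv:C(F')\to Z_0(X_{0,F'})$.

Given a zero-cycle on $X_K$, pull it back to $X_{0,\tilde K}$ and specialize
successively at $\tau_r=0,\dots,\tau_1=0$, as in \cite[Sec.20.3]{fulton}. This
gives a homomorphism
$$
\spc:Z_0(X_K)\to Z_0(X_{0,F})^A.
$$
It preserves degrees and effectivity, and it commutes with extensions of $F$.

\begin{lem}\label{sp.lem}
If $z$ is rationally equivalent to 0 then $\spc(z)=\dv(f)$ for some
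$f\in C(F)^A$.
\end{lem}

Proof. The pull-back of $z$ to $\tilde K$ is the divisor of an invariant element
of $C(\tilde K)$. So it is enough to consider one step, from $F'(\!(\tau)\!)$ to
$F'$. We need an $A$-equivariant homomorphism $C\bigl(F'(\!(\tau)\!)\bigr)\to
C(F')$ that commutes with taking divisors and specializing.

Let $f$ be a function on an integral curve $\Gamma$, and let $\bar\Gamma$ be the
closure of $\Gamma$ over $F'[[\tau]]$. The tame symbols of $\{\tau,f\}$ along all
curves of the excellent surface $\bar\Gamma$ have total divisor 0 \cite{kato}. The
horizontal curves contribute, up to sign, the specialization of $\dv(f)$. So the
tame symbols along the vertical curves, or their inverses, give an element of
$C(F')$ with the required divisor.

An element of $A$ sends $\tau$ to $\pm\tau$. Changing the sign of $\tau$ or of $f$
changes each tame symbol at most by a sign. So the map is well defined and
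equivariant. \qed
\medskip

An invariant element of $C(F)$ need not descend to the quotient curve; only its
square does. This produces relations that are not covered by the reciprocity law
(\ref{not}.4). The next lemma shows that Saltman's class satisfies them too.

\begin{lem}\label{half.lem}
Let $B$ be a smooth projective integral curve over $F$, and let
$c:V\to F(B)^*/2$ be admissible. Set $\alpha:=\beta(c)\in\Br(B)$. If
$g\in F(B)^*$ represents $c(\chi)$ for some $\chi\in V$ then
$$
\sum_{b\in B}\bigl\lfloor\tfrac12\ord_b(g)\bigr\rfloor\cores_{F(b)/F}\alpha(b)=0.
$$
\end{lem}

Proof. By (\ref{not}.4), the sum does not change if we multiply $g$ by a square.
This settles the case $\chi=0$.

Otherwise choose $\psi,\psi'\in\chi^\perp$ with $\omega(\psi,\psi')=1$. Then
$\alpha=\bigl(c(\psi),c(\psi')\bigr)$ and
$\bigl(g,c(\psi)\bigr)=\bigl(g,c(\psi')\bigr)=0$. The conic
$gx^2+c(\psi)y^2=1$ has a point with $xy\neq0$. Replacing $g$ by $gx^2$, we may
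thus assume that $c(\psi)$ is the class of $1-g$.

At a zero of $g$, the function $1-g$ is a square in the completion, so
$\alpha(b)=0$. At a pole of $g$, the functions $1-g$ and $g$ have the same square
class in the completion. There $\alpha=\bigl(g,c(\psi')\bigr)=0$, so again
$\alpha(b)=0$. Hence every term of the sum vanishes. \qed

\begin{lem}\label{rel.lem}
If $f\in C(F)^A$ then $\br(\dv f)=0$ and $\pa_i(\dv f)=0$.
\end{lem}

Proof. We may assume that $f$ is supported on one $A$-orbit of integral curves.
Let $\Gamma$ be the normalization of their union and $B:=\Gamma/A$. The generic
fiber of $\Gamma\to B$ is an orbit of some type $(F(B),U,c)$. The function
$g:=f^2$ is invariant, so it lies in $F(B)^*$. It is a square on $\Gamma$, so it
represents $c(\chi)$ for some $\chi\in U$.

The reduced fiber $O_b$ over a closed point $b\in B$ is an orbit whose subspace is
$$
U_b=\{\psi\in U:\ord_bc(\psi)\mbox{ is even}\}.
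$$
The ramification index over $b$ is $[U:U_b]\leq2$. Therefore, on $\Gamma$,
$$
\dv(f)=\sum_b\tfrac12[U:U_b]\ord_b(g)\,[O_b].
\eqno{(\ref{rel.lem}.1)}
$$
By Lemma \ref{push.lem}, we can compute the invariants from this formula.

Write $(I,U_0)$ for either $(\br,V)$ or $(\pa_i,\langle\sigma_i\rangle)$. Only
points with $U_b=U_0$ contribute to $I(\dv f)$, and we may assume that there is
such a point. Then $U$ contains $U_0$ with index $\leq2$. So $\dim U\leq5$, and
(\ref{test.say}.1) applies to $F(B)\{U,c\}$.

If some $s_l$ is a square in this field, then $\sigma_l\in U$ and $c(\sigma_l)=1$.
Then $\sigma_l\in U_b$ for every $b$, so $\sigma_l\in U_0$. On the other hand,
(b) requires $\dim U\geq3$ by (\ref{dich.lem}.2). We conclude the following.

-- If $I=\br$ then $c|_V$ is admissible. Set $\alpha:=\beta(c|_V)\in\Br(B)$ and
$\xi(b):=\cores_{F(b)/F}\alpha(b)$.

-- If $I=\pa_i$ then $c(\sigma_i)=1$. Set $\xi(b):=[F(b):F]\bmod2$.

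\noindent
In both cases $\sum_b\ord_b(h)\xi(b)=0$ for every $h\in F(B)^*$, and
$\xi(b)=I(O_b)$ if $U_b=U_0$. Furthermore, $\xi(b)=0$ if $U_b\not\supset U_0$. In
the first case this follows from (\ref{dich.lem}.2), and in the second case there
are no such points.

Assume that $U\neq U_0$. By (\ref{rel.lem}.1), $I(\dv f)$ is the sum of the
$\ord_b(g)\xi(b)$ over the points with $U_b=U_0$. At any other point, either
$U_b=U$ and $\ord_b(g)$ is even, or $U_b\not\supset U_0$ and $\xi(b)=0$. So
$I(\dv f)=\sum_b\ord_b(g)\xi(b)=0$.

Assume that $U=U_0$. Then (\ref{rel.lem}.1) gives
$I(\dv f)=\sum_b\lfloor\frac12\ord_b(g)\rfloor\xi(b)$. For $I=\br$ this vanishes
by Lemma \ref{half.lem}. For $I=\pa_i$ it vanishes since $g$ is a square. \qed

\begin{say}[Proof of Proposition \ref{inv.prop}]
By Lemmas \ref{sp.lem} and \ref{rel.lem}, the maps $\br\circ\spc$ and
$\pa_i\circ\spc$ factor through $\CH_0(X_K)$.

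By (\ref{orb.say}.1), a point of $X$ over $F\{U,c\}$ is an equivariant morphism
$O\times_F\spec\tilde K\to X_0$, where $O$ has type $(F,U,c)$. Since $X_0$ is
proper, it specializes to an equivariant morphism $\phi:O\to X_{0,F}$, and
$\spc(x)=\phi_*[O]$. So (1) follows from Lemma \ref{push.lem}.

An orbit $O$ that contributes to $\br$ has degree $16[F_O:F]$, and
$\ind\br(O)\leq2^{[F_O:F]}$ by (\ref{not}.1). This gives (2). \qed
\end{say}

\section{Stable birational types of symmetric powers}\label{sec.sym}

A birational map between symmetric powers need not preserve rational equivalence
classes of cycles. So the bound (\ref{inv.prop}.2) is not enough. We need a bound
that holds for the image of a cycle under an arbitrary rational map.

\begin{say}[Rational maps between symmetric powers]\label{theta.say}
Let
$$
\Theta:\sym^eX\times\a^b\map\sym^dX
$$
be a rational map defined over $\kappa\lt$. Let $E$ be an \'etale algebra of
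degree $e$ over $K=F\lt$ such that $X(E)\neq\emptyset$. The Weil restriction $R_E$
of $X_E$ is rational over $K$ by (\ref{not}.5), and it dominates $\sym^eX_K$.

Any two $K$-points of $R_E$ are connected by a rational curve defined over $K$.
This is clear for products of conics. For Grassmannians, Witt's theorem shows that
two isotropic subspaces of the same dimension differ by a product of reflections.
Since $n>2m$, some reflection preserves a given subspace, so we may use an even
number of reflections. In each consecutive pair, move the vector of the second
reflection linearly to the vector of the first. This connects the product to the
identity.

A rational curve in $\sym^dX$ gives a rational equivalence. Thus $\Theta(w)$ has
the same class for all $K$-points $w$ of $R_E\times\a^b$ at which $\Theta$ is
defined. We denote this class by
$$
\Theta(E)\in\CH_0(X_K).
$$
It depends only on the isomorphism class of $E$, and it commutes with extensions
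of $F$. Moreover, if $K\subset L\subset L'$ are finite extensions and
$X(L)\neq\emptyset$, then
$$
\Theta(E'\times L')=\Theta\bigl(E'\times L^{[L':L]}\bigr).
\eqno{(\ref{theta.say}.1)}
$$
Indeed, let $S$ be the Weil restriction of $\sym^{[L':L]}(X_L)$ from $L$ to $K$.
For both algebras, the map to $\sym^eX$ factors through a dominant map to
$R_{E'}\times S$. This variety is rational, so any two of its general $K$-points
are connected by a rational curve.
\end{say}

\begin{say}[Families of splitting fields]\label{fam.say}
Let $L/F\lt$ be finite with $X(L)\neq\emptyset$, and write it as in
(\ref{ext.say}.1). View $c^0=(c_1,\dots,c_r)$ as an $F_L$-point of $T=\gm^r$. For
any field $F'$ and any $c\in T(F')$, the same formula defines a totally ramified
extension $L(F',c)$ of $F'\lt$. For $\chi\in U(L)$, the square class of $t^\chi$
in $L(F',c)$ is the value at $c$ of a character of $T$. These characters give an
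injection $U(L)\to\hat T/2$.

We construct an isogeny of tori $T'\to T$, a monomial family $P\to T'$ and an
integer $\ell(L)$ with the following properties.
\begin{enumerate}
\item The point $c^0$ lifts to $P(F_L)$.
\item If $c\in T(F')$ lifts to $P(F')$ then $X$ has a point over $L(F',c)$.
\item Every class in $\Brn(P)$ has index at most $2^{\ell(L)}$.
\end{enumerate}
By (\ref{test.say}.1) and (\ref{dich.lem}.2), there are 3 cases.

(i) $\rho(L)\leq5$, and either some $s_i$ is a square in $L$ or $t^\chi$ is a
square for all $\chi$ in a hyperplane of $V$. Let $P=T'$ be obtained by extracting
the square roots of the corresponding 1 or 3 independent characters. Set
$\ell(L):=0$.

(ii) $\rho(L)\leq5$ and (i) fails. Then $V\subset U(L)$ and (b) holds. Let $T'=T$
and let $P$ be the product of the 5 conic bundles. After a change of coordinates
on $T$, it is $W\times\gm^{r-4}$. Set $\ell(L):=1$. Then (3) follows from
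Corollary \ref{WN.cor}.

(iii) $\rho(L)\geq6$. Group the entries of $q$ according to the cosets of $U(L)$.
Up to a monomial factor, each group becomes over $L(F',c)$ a diagonal form
$q_\nu(c)$. Its entries are characters in those $\rho(L)$ coordinates $c_j$ for
which $n_j$ is even. By Springer's theorem, the Witt index of $q$ over $L(F',c)$
is $\sum_\nu\iw(q_\nu(c))$. Set $w_\nu:=\iw(q_\nu(c^0))$.

Let $T'$ be the torus obtained by extracting the square roots of the discriminants
of those $q_\nu$ for which $q_\nu(c^0)$ is hyperbolic. For these $\nu$ replace
$w_\nu$ by $w_\nu-1$. This loses nothing, since a form of dimension $2w$ with
square discriminant and Witt index $\geq w-1$ is hyperbolic. Let $P\to T'$ be the
fiber product of the families of totally isotropic $w_\nu$-dimensional subspaces
of the $q_\nu$. It is the product of a torus with a monomial family over a torus
of dimension $\rho(L)$. By Lemma \ref{mon.lem} and (\ref{not}.3), property (3)
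holds with $\ell(L):=\lfloor\rho(L)/2\rfloor$.

In case (ii), $\ram(L)$ is a multiple of 16. In case (iii) we have
$\ram(L)\geq2^{\rho(L)}\geq16\ell(L)+16$. So we always have
$16\ell(L)\leq\ram(L)$, and more precisely:
\begin{enumerate}
\item[(4)] If $\ell(L)>0$, then either $\ram(L)-16\ell(L)\geq16$, or
$V\subset U(L)$ and $\ram(L)=16$.
\end{enumerate}
For an \'etale algebra $E=\prod L_i$ set
$\ell(E):=\sum_i[F_{L_i}:F]\,\ell(L_i)$. Then $16\ell(E)\leq\deg E$.
\end{say}

\begin{prop}\label{bound.prop}
For every $\Theta$ and $E$ as in (\ref{theta.say}), the class
$\br\bigl(\Theta(E)\bigr)$ has index at most $2^{\ell(E)}$.
\end{prop}

Proof. Write $E=\prod L_i$, and set $F_i:=F_{L_i}$ and $f_i:=[F_i:F]$. Let
$P_i\to T'_i$ be the family attached to $L_i$. Define $F_0$ and $F_{0i}$ as in
Lemma \ref{symbr.lem}, and let $c^{(i)}\in T(F_{0i})$ be the image of the marked
point. Set
$$
E_0:=\prod_iL_i\bigl(F_{0i},c^{(i)}\bigr).
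$$
This is an \'etale algebra of degree $e$ over $F_0\lt$, and $X(E_0)\neq\emptyset$
by (\ref{fam.say}.2). The class $\gamma:=\br\bigl(\Theta(E_0)\bigr)$ lies in
$\Brn(F_0)$. By Lemma \ref{symbr.lem}, (\ref{fam.say}.3) and (\ref{not}.1), its
index is at most $2^{\ell(E)}$.

It remains to find a purely transcendental extension $F''/F$ and an embedding
$F_0\to F''$ over $\kappa$ such that $E$ and $E_0$ become isomorphic over
$F''\lt$. Then $\br(\Theta(E))$ and $\gamma$ agree over $F''$, and we conclude by
(\ref{not}.1).

By (\ref{fam.say}.1) we have a point of $P_i(F_i)$; let $c'_i\in T'_i(F_i)$ be its
image. Let $n_0$ be an even integer divisible by all the exponents $n_j$ that
occur in (\ref{ext.say}.1) for the various $L_i$. Let $P_i^*$ be the pull-back of
$(P_i)_{F_i}$ by the map $\lambda\mapsto c'_i\lambda^{n_0}$ of $T'_i$. It is the
product of $T'_i$ with the fiber over $c'_i$, so it is rational over $F_i$. It
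dominates $(P_i)_{F_i}$. Along $P_i^*$ the coordinates $c_j$ change only by
$n_0$th powers, so the fields $L_i(\,\cdot\,,c)$ are base changes of $L_i$.

Let $F''$ be the function field of the product of the Weil restrictions of the
$P_i^*$ from $F_i$ to $F$. This product is rational over $F$, and it dominates
$\prod(\sym^{f_i}P_i)_F$. So we get an embedding $F_0\to F''$ for which
$F_{0i}\otimes_{F_0}F''=F_i\otimes_FF''$. It has the required property. \qed

\begin{say}[Proof of Theorem \ref{five.thm}]\label{five.pf}
Let $F=\kappa(W^N)$, with its tautological admissible homomorphisms
$c_1,\dots,c_N$. Set $D:=\prod_jF\{V,c_j\}$. Every point of $Y(D)$ gives a cycle
$z$ of degree $16N$. By Proposition \ref{inv.prop} and Corollary \ref{WN.cor},
$\br(z)=\sum\beta_j$ has index $2^N$.

Let $y$ be the cycle of degree 8 given by a point over $F\{H,1\}$, where
$H\subset V$ is a hyperplane. Then $\br(y)=0$. Given $l\geq0$, take $N>l/2$. The
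cycle $z-(2N-l)y$ has degree $8l$, and by (\ref{inv.prop}.2) it is not equivalent
to an effective cycle. So $\CH_0(Y)$ is unbounded.

Suppose next that there is a birational map
$$
\Phi:\sym^{16N}Y\times\a^a\map\sym^eY\times\a^b.
$$
Let $\Theta$ be the first component of $\Phi^{-1}$. The $F\lt$-points of
$R_D\times\a^a$ are Zariski dense. Take a general one, with cycle $z$. Its image
under $\Phi$ gives a reduced subscheme $\spec E\subset Y_{F\lt}$ of degree $e$,
and $\Theta(E)=[z]$. By Proposition \ref{bound.prop},
$$
16N\leq16\ell(E)\leq e.
$$
If $e$ is a multiple of 16, then by symmetry $e=16N$. \qed
\end{say}

\begin{say}[Proof of Theorem \ref{main.thm}]
The odd symmetric powers are stably birational to $X$ by \cite[Sec.9]{k-quad}. For
the converse we may, by (\ref{gen.say}), replace the generic quadric with the test
quadric. Assume that $d>e$ and that there is a birational map
$$
\Phi:\sym^dX\times\a^a\map\sym^eX\times\a^b.
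$$
By (\ref{test.say}.1), $X$ has points of degree 2 but none of odd degree. So the
$\kappa\lt$-points are dense in the even symmetric powers, and the odd ones have
no such points. Thus $d\equiv e\bmod 2$. We assume that both are even and derive a
contradiction.

Write $d=16N+2\delta$ with $0\leq\delta\leq7$. Let $F$ and $c_j$ be as in
(\ref{five.pf}). For each subset $S\subset\{1,\dots,30\}$ with $\delta$ elements,
set
$$
D_S:=\prod_{j=1}^NF\{V,c_j\}\times\prod_{i\in S}F\{\langle\sigma_i\rangle,1\}.
$$
This algebra has degree $d$. Let $\Theta$ be the first component of $\Phi^{-1}$.
As in (\ref{five.pf}), a general point of $R_{D_S}\times\a^a$, with cycle $z_S$,
gives an \'etale algebra $E_S$ of degree $e$ such that $\Theta(E_S)=[z_S]$. By
Proposition \ref{inv.prop},
$$
\br\bigl(\Theta(E_S)\bigr)=\beta_1+\cdots+\beta_N,\qtq{and}
\pa_i\bigl(\Theta(E_S)\bigr)=1\ \Leftrightarrow\ i\in S.
$$
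The first formula and Proposition \ref{bound.prop} give $\ell(E_S)\geq N$. Hence
$e=16N+2\epsilon$ with $0\leq\epsilon<\delta$, and $\ell(E_S)=N$.

Since $e-16\ell(E_S)<16$, we see from (\ref{fam.say}.4) that every factor $L$ of
$E_S$ with $\ell(L)>0$ has $V\subset U(L)$ and $\ram(L)=16$. Now extend $F$ to its
algebraic closure $\bar F$. These factors become $N$ copies of $\bar F\{V,1\}$.

The remaining factors have total degree $2\epsilon\leq12$. By (\ref{test.say}.1)
and (\ref{dich.lem}.2), each of them contains one of the 30 quadratic fields
$\bar F\{\langle\sigma_i\rangle,1\}$, or one of the 15 fields $\bar F\{H,1\}$ of
degree 8, where $H\subset V$ is a hyperplane. The variety $X$ has points over all
these fields. By (\ref{theta.say}.1), we can replace the remaining factors with a
product of such fields without changing $\Theta(E_S)$.

At most one field of degree 8 can occur in this product. So, over $\bar F$, the
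classes $\Theta(E_S)$ take at most
$$
\binom{29+\epsilon}{\epsilon}+15\binom{25+\epsilon}{\epsilon-4}
$$
different values, where the second term is 0 for $\epsilon<4$. For
$\epsilon=0,\dots,6$ these numbers are
$$
1,\quad 30,\quad 465,\quad 4960,\quad 40935,\quad 278706,\quad 1630135.
$$
On the other hand, the invariants $\pa_i$ show that the $\Theta(E_S)$ are pairwise
distinct over $\bar F$. Their number is
$\binom{30}{\delta}\geq\binom{30}{\epsilon+1}$, and for $\epsilon=0,\dots,6$ the
latter equals
$$
30,\quad 435,\quad 4060,\quad 27405,\quad 142506,\quad 593775,\quad 2035800.
$$
In every case this is a contradiction. \qed
\end{say}

\end{document}
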